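\documentclass[a4paper,oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ev}{\mathrm{ev}}
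\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title{The relations between integral cohomology operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a presentation by generators and relations of all primary cohomology operations with finitely generated coefficient groups, stable or not, in any number of variables of positive degree. The relations are those of the mod $p$ theory, together with a short explicit list which we prove to be complete. We deduce a closed description of the integral cohomology ring of $K(A,n)$ for $n\ge2$, at every prime and functorially in the finitely generated group $A$. Its higher torsion is governed by a de Rham--Witt complex. The same results hold for $E_\infty$-algebras, and for cosimplicial commutative rings, whose universal examples are dual to the derived functors of the divided power functors.
\end{abstract}

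\maketitle

\tableofcontents

\section{Introduction}

The subject of this article is the collection of all natural operations on the cohomology of a space, with coefficients in $\Z$ or in any finitely generated abelian group. An operation from $H^n(-;A)$ to $H^m(-;B)$ is the same thing as an element of $H^m(K(A,n);B)$, and operations in several variables correspond to classes on products of Eilenberg--Mac Lane spaces. To understand the operations one must know these groups together with their cup products, their dependence on $A$, and the law by which their elements compose. With coefficients in $\Fp$, all of this is contained in one statement, due to Serre and Cartan \cite{serre,cartan}: the cohomology of a product of spaces $K(\Z/p,n)$ is a free unstable algebra over the Steenrod algebra. We prove here the corresponding statement over $\Z$.

\bigskip

Earlier work on the integral problem falls into two parts. The first concerns the homology of $K(A,n)$ as a functor of $A$. Cartan gave a presentation of it in \cite[Exp.~11]{cartan}. Breen, Mikhailov and Touz\'e \cite{BMT} looked for closed formulas, by way of the derived functors $L_*\Gamma^d(A,n)$ of the divided powers. For $A$ free they computed these functors for $d\le4$, and they expressed the homology of $K(A,3)$ by the cycles of a Koszul complex, or of a `skew' Koszul complex at the prime $2$. Zakharov \cite{zakharov} has since proved that the Dold--Puppe isomorphism, which relates homology to derived functors, is natural for all finitely generated $A$ when $n\ge2$.

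The second part concerns the operations themselves. Moore deduced from Cartan's computations that they are generated by sums, cup products, coefficient homomorphisms, Bocksteins, Steenrod operations and Pontryagin powers (see \cite{steenrod}). Many relations between these generators are classical \cite{thomas,BT}. The Bockstein spectral sequence of $K(A,n)$ is known \cite{browder,may}, and so are the stable integral operations \cite{kochman}. To our knowledge, however, no list of unstable relations has been shown to be complete. The low degree tables of Percy \cite{percy} exhibit relations for which no general formulation was available, and \cite{JP} discusses the resulting difficulties.

\bigskip

Our results are the following. The first is the main one.
\begin{enumerate}
\item[(1)] We give a complete set of relations (theorem \ref{thm-main}). The groups $H^*(X;\Z)$ and $H^*(X;\Z/p^r)$ of a space form an \emph{integral unstable algebra}, a structure defined by the usual mod $p$ axioms and the identities (B), (M1), (M2), (P1)--(P5) below. For a finite product of Eilenberg--Mac Lane spaces of finitely generated groups, this algebra is free.
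\end{enumerate}
Thus every identity between primary operations which is true in all spaces is a formal consequence of these. The free objects can moreover be written down.
\begin{enumerate}
\item[(2)] We describe the rings $H^*(K(A,n);\Zp)$ and $H^*(K(A,n);\Z/p^r)$, functorially in $A$, for all $p$ and all $n\ge2$ (theorem \ref{thm-ring}). For $p$ odd they are the cohomology rings of an explicit free commutative differential graded algebra. For every $p$ they are fibre products of such a ring with a ring of mod $p$ Bockstein cycles.
\item[(3)] We identify the higher torsion with a de Rham--Witt complex (proposition \ref{prop-dRW}). For $A$ free there is a natural surjection of rings
\[
H^*(K(A,n);\Z/p^r)\longrightarrow \Sym(A^\vee)\otimes W_r\Omega^*_R\;,
\]
where $R$ is an explicit polynomial $\Fp$-algebra. Its kernel is an explicit ideal killed by $p$. The Teichm\"uller map corresponds to an iterated Pontryagin power.
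\item[(4)] We obtain the analogues of (1) and (2) for $E_\infty$-algebras and for cosimplicial commutative rings over $\Z$ (theorem \ref{thm-variants}).
\end{enumerate}
The Koszul cycles of \cite{BMT} reappear in (2) as the case where $A$ is free and $n=3$, in which $R=\Fp$. We do not consider strict polynomial structures. For $K(A,1)$ at the prime $2$ we obtain the functorial presentation (1), but not the closed form (2).

\bigskip

The text is organized as follows. Section \ref{sec-bock} contains two lemmas on Bockstein operations, and section \ref{sec-statement} states the relations and the main theorem. In section \ref{sec-relations} we prove that the relations hold. The method is to show that an identity of small weight can be tested in a strictly commutative algebra and modulo $p$. Section \ref{sec-recognition} contains the argument for completeness: we run the Bockstein spectral sequence inside an abstract algebra satisfying the relations, although no long exact sequence is available there. The main theorem is deduced in section \ref{sec-EM}. Sections \ref{sec-ring} and \ref{sec-variants} are devoted to (2)--(4).

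\bigskip

\noindent\emph{Notation.} The ground ring $\kk$ is $\Z$ or $\Zp$, and $p$ always denotes a prime which is not invertible in $\kk$. A complex is a cochain complex of torsion-free $\kk$-modules. It is of finite type if its cohomology is finitely generated in each degree. Elements are homogeneous, and are called even or odd according to their degree. A graded commutative algebra is \emph{strictly commutative} if its odd elements have square zero. The free one on $N$ is $\Sym(N)=S(N^\ev)\otimes\Lambda(N^\odd)$.

\section{Bockstein modules}\label{sec-bock}

\subsection{Definition and examples}

\begin{definition}
A \emph{Bockstein module} $\cA$ consists of graded $\kk$-modules $\cA_\infty$ and $\cA_{p,r}$, for all $p$ and all $r\ge1$, and of linear maps
\[
\rho_r:\cA_\infty\to\cA_r,\qquad F:\cA_{r+1}\to\cA_r,\qquad V:\cA_r\to\cA_{r+1},\qquad \delta_r:\cA_r\to\cA_\infty .
\]
Here and below $\cA_r$ stands for $\cA_{p,r}$, and $r$ is called the \emph{level}. The map $\delta_r$ has degree $1$, the others have degree $0$, and we require
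\begin{equation}\tag{B}
\begin{gathered}
p\cA_1=0,\qquad FV=p,\qquad VF=p,\qquad F\rho_{r+1}=\rho_r,\qquad V\rho_r=p\rho_{r+1},\\
\delta_{r+1}V=\delta_r,\qquad \delta_rF=p\delta_{r+1},\qquad \delta_r\rho_r=0 .
\end{gathered}
\end{equation}
\end{definition}

It follows that $p^r\cA_r=0$. We put $d=\rho_r\delta_r$ on $\cA_r$, and we write $\beta$ for $d$ in level $1$. Then $d^2=0$, $FdV=d$, $dF=pFd$ and $Vd=p\,dV$. For $u\in\cA_\infty$ and $x\in\cA_r$ we define three elements of $\cA_1$:
\[
\bar u=\rho_1u,\qquad \bar x=F^{r-1}x,\qquad \partial x=\rho_1\delta_rx=\overline{dx}.
\]
The following formulas will be used constantly:
\begin{equation}\label{eq-bar}
\overline{Fx}=\bar x,\quad \overline{Vx}=0,\quad \partial F=0,\quad \partial V=\partial,\quad \partial\rho_r=0,\quad \beta\bar x=p^{r-1}\partial x,\quad \beta\partial=0 .
\end{equation}

A complex $C$ defines a Bockstein module $\cH(C)$, with $\cH_\infty(C)=H^*(C)$ and $\cH_r(C)=H^*(C/p^r)$. The maps $\rho_r$ and $F$ are reductions, $V[c]=[pc]$, and $\delta_r[c]=[p^{-r}d_Cc]$. A Bockstein module of this form will be called \emph{exact}, and \emph{of finite type} if $C$ is. For a space $X$ we write $\cH(X)$ for $\cH(C^*(X;\kk))$.

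The \emph{elementary complexes} are $M(n,\infty)$, which is $\kk$ placed in degree $n$, and $M(n,r)=(\kk\xrightarrow{p^r}\kk)$, placed in degrees $n$ and $n+1$. Homotopy classes of maps $M(n,r)\to C$ correspond to elements of $\cH^n_r(C)$. The module $\cH(M(n,r))$ is the free Bockstein module on its tautological class $x$. Indeed, for $r$ finite the free module is spanned by the elements $F^jx$, $V^jx$, $\delta_rx$ and $\rho_s\delta_rx$, and (B) bounds their orders by those which they have in $\cH(M(n,r))$. The case $r=\infty$ is clear.

\subsection{A comparison lemma}
For any Bockstein module $\cA$ we put
\[
I_1=0,\qquad I_r=V\cA_{r-1}+dV\cA_{r-1}\quad(r\ge2),\qquad I_\infty=\sum_{p,r}\delta_r\cA_{p,r},
\]
and $Q_r\cA=\cA_r/I_r$. If $\cA=\cH(C)$, then $(Q_r\cA,d)$ is the $r$th page of the Bockstein spectral sequence of $C$. In particular $F$ induces isomorphisms
\begin{equation}\label{eq-pages}
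Q_{r+1}\cA\simeq H(Q_r\cA,d).
\end{equation}
Moreover $Q_\infty\cA$ is then $H^*(C)$ modulo torsion. If $C$ is of finite type, $\rho_r$ induces an isomorphism $Q_\infty\cA\otimes\Fp\simeq Q_r\cA$ in any given degree for $r$ large.

\begin{lemma}\label{lm-compare}
Let $\phi:\cA\to\cH$ be a morphism of Bockstein modules, with $\cH$ exact. If $Q_r\phi$ is bijective for all $p$ and all $r\le\infty$, then $\phi$ is an isomorphism.
\end{lemma}

\begin{proof}
By induction on $r$, $\phi$ is onto in each finite level. It is then onto in level $\infty$ as well.

Suppose that $\phi$ is injective in level $r$, and let $x\in\cA_{r+1}$ be in its kernel. Then $x=Vy+dVz$, and $0=\overline{\phi x}=\partial\phi z$. The coefficient sequence $\Z/p\to\Z/p^{r+1}\to\Z/p^r$ shows that $\phi z$ is in the image of $F$. Hence $z=Fz'$ for some $z'$, and $dVz=p\,dz'=VFdz'$. Thus $x=Vy'$ for some $y'$. The coefficient sequence $\Z/p^r\to\Z/p^{r+1}\to\Z/p$ now shows that $\phi y'$ is in the image of $\rho_r\delta_1$. Hence $y'=\rho_r\delta_1t$, and $x=p\rho_{r+1}\delta_1t=0$.

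Finally let $u\in\cA_\infty$ be in the kernel. It is a finite sum of elements $\delta y_p$, with $y_p$ in some $\cA_{p,r}$ and one term for each prime. Each $\delta\phi y_p$ is $p$-primary, so it vanishes. Therefore $\phi y_p$ is in the image of $\rho_r$. The same is then true of $y_p$, and $\delta y_p=0$.
\end{proof}

\subsection{Acyclic subspaces}
If $J$ is a graded vector space with a differential $\beta$, we denote by $Z(J)$ its cycles. We put $Z(J)[\epsilon]=Z(J)\oplus\epsilon Z(J)$, where $\epsilon$ has degree $-1$.

\begin{lemma}\label{lm-acyclic}
Let $\kk=\Zp$, let $C$ be of finite type, and let $J\subset\cH_1(C)$ be a graded subspace which is stable under $\beta$ and acyclic. Let $\cJ$ be the Bockstein submodule generated by $J$, so that $\cJ_\infty=\delta_1J$ and $\cJ_r=V^{r-1}J+dV^{r-1}J$.
\begin{enumerate}
\item[(a)] The quotient $\cH(C)/\cJ$ is exact and of finite type.
\item[(b)] The maps $u\mapsto\bar u$ and $x\mapsto\bar x+\epsilon\,\partial x$ are isomorphisms $\cJ_\infty\simeq Z(J)$ and $\cJ_r\simeq Z(J)[\epsilon]$, for $2\le r<\infty$.
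\item[(c)] Let $\pi:C\to C'$ be a map to a complex of finite type, such that $\cH_1(\pi)$ is onto with kernel $J$. Then $\cH(\pi)$ is onto with kernel $\cJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $J$ of the form $\{j_a,\beta j_a\}$. The $j_a$ define a map $f$ from $N=\bigoplus M(|j_a|,1)$ to $C$, which identifies $\cH_1(N)$ with $J$. By inspection of $M(n,1)$, the maps of (b) are isomorphisms on $\cH(N)$. Hence $\cH(f)$ is injective with image $\cJ$, and its cokernel is $\cH(\mathrm{Cone}\,f)$. This proves (a) and (b). In (c) the map $\pi f$ is null-homotopic. The induced map $\mathrm{Cone}\,f\to C'$ is a quasi-isomorphism modulo $p$, hence a quasi-isomorphism.
\end{proof}

\section{The description of the operations}\label{sec-statement}

\subsection{Witt systems}
The next definition involves two operations $\Sq_1$ and $\Sq_2$ which exist only for $p=2$. \emph{When $p$ is odd, all terms containing them are to be deleted.} For $x$ of finite level we put
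\[
\theta(x)=\bar x^{\,p-1}\,\partial x+\Sq_1\beta\bar x .
\]

\begin{definition}\label{def-witt}
A \emph{Witt system} is a Bockstein module $\cA$ equipped with
\begin{itemize}
\item a unital graded commutative $\kk$-algebra structure on each $\cA_r$, $r\le\infty$;
\item maps $\PP:\cA^n_r\to\cA^{pn}_{r+1}$, for $n$ even and $r<\infty$;
\item for $p=2$, additive maps $\Sq_j:\cA_1^n\to\cA_1^{2n-j}$, for $j=1,2$.
\end{itemize}
The products satisfy the following conditions.
\begin{enumerate}
\item[(M1)] $F$ and $\rho_r$ are morphisms of algebras, $d$ is a derivation, and
\[V(x\cdot Fy)=Vx\cdot y,\qquad \delta_r(x\cdot\rho_ru)=\delta_rx\cdot u .\]
\item[(M2)] If $p=2$ and $x\in\cA_r$ is odd, then $x^2=\rho_r\delta_1\Sq_1\bar x$. This includes $r=\infty$, with $\rho_\infty=\mathrm{id}$.
\end{enumerate}
For even elements $x,y\in\cA_r$, $z\in\cA_{r+1}$ and $u\in\cA_\infty$, we require
\begin{gather}
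F\PP x=x^p,\qquad \PP Fz=z^p,\qquad \PP\rho_ru=\rho_{r+1}u^p,\qquad \PP Vx=p^{p-2}V^2(x^p),\tag{P1}\\
\PP(x+y)=\PP x+\PP y+V\Big(\sum_{0<i<p}\tfrac1p\tbinom pi\,x^iy^{p-i}\Big)\qquad(|x|=|y|),\tag{P2}\\
Fd\,\PP x=x^{p-1}dx+V^{r-1}\Sq_1\partial x,\tag{P3}\\
\PP(xy)=\PP x\cdot\PP y+V^r\big((\beta\bar x)^2\,\Sq_2\bar y+(\beta\bar y)^2\,\Sq_2\bar x\big).\tag{P4}
\end{gather}
For odd elements $x,y\in\cA_r$, we require
\begin{equation}\tag{P5}
\PP(xy)=dV^r\big(\bar y^2\,\Sq_1\bar x\big)+V^r\big(\theta(x)\,\Sq_1\bar y+\theta(y)\,\Sq_1\bar x\big).
\end{equation}
A Witt system is \emph{strict} if $\Sq_1=\Sq_2=0$.
\end{definition}

For $p$ odd, (P4) and (P5) thus read $\PP(xy)=\PP x\,\PP y$ and $\PP(xy)=0$. For every $p$, the relations (P1) and (P3) give
\begin{equation}\label{eq-barP}
\overline{\PP x}=\bar x^{\,p},\qquad \partial\PP x=\theta(x).
\end{equation}

\begin{example}\label{ex-cdga}
Let $C$ be a torsion-free commutative differential graded algebra. If $c$ is even and $d_Cc=p^rb$, then $d_C(c^p)=p^{r+1}c^{p-1}b$. The formula $\PP[c]=[c^p]$ makes $\cH(C)$ a strict Witt system. Each of the relations already holds between the obvious representing cochains.
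\end{example}

\subsection{The main theorem}

\begin{definition}
An \emph{integral unstable algebra} is a non-negatively graded Witt system over $\Z$ in which each $\cA_{p,1}$ is an unstable algebra over the mod $p$ Steenrod algebra, for the given product and the given Bockstein $\beta$. For $p=2$ we require that $\Sq_j=\Sq^{n-j}$ in degree $n$.
\end{definition}

All these axioms are equations, so that free objects exist.

\begin{theorem}\label{thm-main}
\begin{enumerate}
\item[(i)] For every space $X$, the Bockstein module $\cH(X)$ is an integral unstable algebra, naturally in $X$.
\item[(ii)] Let $K=\prod_iK(\Z/m_i,n_i)$ be a finite product, where each $m_i$ is zero or a prime power and each $n_i\ge1$. Then $\cH(K)$ is the free integral unstable algebra on the fundamental classes $x_i\in H^{n_i}(K;\Z/m_i)$.
\end{enumerate}
\end{theorem}

Part (i) is proved in section \ref{sec-relations} and part (ii) in section \ref{sec-EM}. Since $K$ represents the functor $\prod_iH^{n_i}(-;\Z/m_i)$, the theorem has the following meaning.

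\begin{corollary}\label{cor-ops}
Decompose all coefficient groups into infinite and primary cyclic groups. Then every cohomology operation with finitely generated coefficients, in finitely many variables of positive degree, is given by an expression in sums, products, $\rho_r$, $\delta_r$, $F$, $V$, $\PP$ and the Steenrod operations. Two expressions define the same operation if and only if their equality follows from the axioms for mod $p$ unstable algebras and from \textup{(B), (M1), (M2), (P1)--(P5)}.
\end{corollary}

Let $A$ be a finitely generated abelian group. We denote by $M_A$ a sum of elementary complexes representing $R\Hom(A[n],\kk)$. In level $r$, the module $\cH(M_A)$ consists of $\Hom(A,\Z/p^r)$ in degree $n$ and $\Ext(A,\Z/p^r)$ in degree $n+1$. The dual of the natural map $C_*(K(A,n))\to A[n]$ gives a natural morphism
\begin{equation}\label{eq-fund}
\cH(M_A)\to\cH(K(A,n)),
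\end{equation}
which sends the tautological classes to the fundamental classes. Since $\cH(M_A)$ is free on the former, we obtain a functorial form of the theorem.

\begin{corollary}
For all $n\ge1$, $\cH(K(A,n))$ is the free integral unstable algebra on the Bockstein module $\cH(M_A)$, naturally in $A$.
\end{corollary}

\begin{remark}
Relations of the form (P1)--(P4) go back to Pontryagin, Whitehead, Wu and Thomas \cite{thomas,BT}, and (P3) refines the formula for the higher Bockstein of a $p$th power \cite{browder}. The point of the theorem is that the list is complete. We nevertheless prove all the relations, since their precise form at the prime $2$ matters. For example, if $s,t\in H^1(X;\Z/2)$, then (P5) gives
\[\PP(st)=\rho_2(\delta_1s\cdot\delta_1t)+V(s^3t+st^3).\]
This is Wu's formula for the Pontryagin square of $w_2$, for a sum of two line bundles.
\end{remark}

\section{The Pontryagin powers of an $E_\infty$-algebra}\label{sec-relations}

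By an $E_\infty$-algebra we mean a complex which is a unital algebra over the Barratt--Eccles operad. The normalized cochains of a space are a natural example \cite{BF}. So are the algebras of example \ref{ex-cdga}. The following statement therefore implies theorem \ref{thm-main}(i).

\begin{theorem}\label{thm-relations}
For every $E_\infty$-algebra $C$, the module $\cH(C)$ is a Witt system, naturally in $C$. If $C$ is commutative, this is the strict structure of example \ref{ex-cdga}.
\end{theorem}

\subsection{Extended powers}
We recall some standard facts from \cite[\S\S1, 2 and 5]{may}. The algebra $\cH_1(C)$ carries additive operations $P^i$ of degree $2i(p-1)$, for $i\in\Z$. They are the Steenrod operations if $C=C^*(X)$. When $p=2$ we use the notation $P^i=\Sq^{2i}$, so that $\beta P^i=\Sq^{2i+1}$, and we put $\Sq_ja=\Sq^{|a|-j}a$. Then $\Sq_0a=a^2$, and
\begin{equation}\label{eq-sq}
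\Sq_1(ab)=a^2\,\Sq_1b+b^2\,\Sq_1a,\qquad \beta\Sq_ja=(|a|-j+1)\,\Sq_{j-1}a\quad(j\ge1).
\end{equation}
If $C$ is commutative, then $P^ia=0$ whenever $2i<|a|$, and $\Sq_1=\Sq_2=0$.

Let $\kk=\Zp$. We denote by $\EE M=\bigoplus_k\EE_kM$ the free $E_\infty$-algebra on a complex $M$, graded by the weight $k$. There is a morphism of $E_\infty$-algebras $\pi:\EE M\to\Sym M$. Suppose that $M$ is elementary. Then $\pi$ is a quasi-isomorphism in weights $k<p$. In weight $p$ the map $\cH_1(\pi)$ is onto, and its kernel $J$ has the basis
\begin{equation}\label{eq-kernel}
P^ie,\quad \beta P^ie\qquad(i\in\Z,\ 2i<|e|),
\end{equation}
where $e$ runs through the basis of $\cH_1(M)$. For $p=2$ and $e$ odd, this list includes $e^2$. In particular $J$ is acyclic.

Now let $M=\bigoplus M_i$ be a finite sum of elementary complexes. Then $\EE M$ has one weight grading for each summand. We say that a class is \emph{small} if it is a sum of terms all of whose weights are at most $p$.

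\begin{lemma}\label{lm-detect}
A small class $z\in\cH_r(\EE M)$ is zero as soon as $\pi z=0$, $\bar z=0$ and $\partial z=0$. The last condition is omitted if $r=\infty$.
\end{lemma}

\begin{proof}
The component of weights $(k_i)$ is quasi-isomorphic to $\bigotimes\EE_{k_i}M_i$, and it is of finite type. If all $k_i\le p$, then $\cH_1(\pi)$ is on this component a tensor product of surjective quasi-isomorphisms for the differential $\beta$. It is therefore onto with acyclic kernel, and we may apply lemma \ref{lm-acyclic}(b),(c).
\end{proof}

\subsection{Proof of theorem \ref{thm-relations}}
The conditions (M1) hold on the cochain level. The other relations may be checked after localizing at $p$. For (M2) in level $\infty$, this is because both sides are killed by $2$. We thus assume that $\kk=\Zp$.

\medskip\noindent{\bf Step 1: The construction of $\PP$.}
Let $M=M(n,r)$ with $n$ even and $r$ finite, and let $x=[c]$ be its tautological class. Since $\partial(x^p)=0$, there is a class $z\in\cH_{r+1}(\EE_pM)$ with $Fz=x^p$. The class $\pi z-[c^p]$ is killed by $F$, so it is of the form $V^r\pi w$ with $w\in\cH_1(\EE_pM)$. We put $\PP x=z-V^rw$. Then
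\[
F\PP x=x^p,\qquad \pi\PP x=[c^p].
\]
The classes $P^i\bar x$ in \eqref{eq-kernel} have degree less than $pn$, and the classes $P^i\partial x$ are odd. Hence
\begin{equation}\label{eq-Jpn}
J^{pn}\subset\beta J .
\end{equation}
By lemma \ref{lm-acyclic}, the difference of two choices of $\PP x$ is determined by its invariant $\partial$, which lies in $\beta J^{pn}=0$. So $\PP x$ is unique.

Any class in $\cH^n_r(C)$ defines a homotopy class of maps $M\to C$, and thereby a map $\cH(\EE M)\to\cH(C)$. We define its Pontryagin power as the image of $\PP x$. This operation is natural. If $C$ is commutative, the map $\EE M\to C$ factors through $\pi$, and we recover example \ref{ex-cdga}.

By naturality it suffices to prove each relation for the tautological classes in $\EE M$, where $M$ has one elementary summand for each variable. Both sides of each relation are then small. They have the same image under $\pi$, by example \ref{ex-cdga}. By lemma \ref{lm-detect}, it remains to compare their invariants $\overline{(\ )}$ and $\partial$.

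\medskip\noindent{\bf Step 2: The relations (M2) and (P3).}
By \eqref{eq-sq}, both sides of (M2) reduce to $\bar x^2$. In finite level, both are killed by $\partial$.

Let $z$ be the difference of the two sides of (P3). Up to sign, $\partial z$ equals
\[(p-1)\,\bar x^{\,p-2}(\partial x)^2+\beta\Sq_1\partial x .\]
Since $\partial x$ is odd, this vanishes for $p$ odd by graded commutativity, and for $p=2$ by \eqref{eq-sq}. Hence $\bar z$ is a $\beta$-cycle in $J^{pn+1}$. It lies in $\beta J^{pn}$, which is zero by \eqref{eq-Jpn}. This proves (P3), so that the formulas \eqref{eq-barP} are now available.

\medskip\noindent{\bf Step 3: The relations (P1) and (P2).}
The first relation of (P1) holds by construction. In each of the three others the two sides have the same reduction. They are killed by $\partial$, because $\theta(Fz)=\theta(\rho_ru)=\theta(Vx)=0$ by \eqref{eq-bar}, and because $\partial$ vanishes on $p$th powers. Both sides of (P2) reduce to $\bar x^p+\bar y^p$. The derivation $\partial$ sends the sum over $i$ in (P2) to
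\[(\bar x+\bar y)^{p-1}(\partial x+\partial y)-\bar x^{\,p-1}\partial x-\bar y^{\,p-1}\partial y=\theta(x+y)-\theta(x)-\theta(y),\]
as required.

\medskip\noindent{\bf Step 4: The relations (P4) and (P5).}
Let $p$ be odd. If $x$ and $y$ are even, then $\theta(xy)=\theta(x)\bar y^p+\bar x^p\theta(y)$. If they are odd, then $(\bar x\bar y)^{p-1}=0$. These two facts give (P4) and (P5).

Let $p=2$. For $x$ and $y$ of any parity, the first formula of \eqref{eq-sq} yields
\begin{equation}\label{eq-theta}
\theta(xy)=\theta(x)\,\bar y^2+\theta(y)\,\bar x^2+(\beta\bar x)^2\,\Sq_1\bar y+(\beta\bar y)^2\,\Sq_1\bar x .
\end{equation}
This is the value of $\partial$ on the left-hand sides of (P4) and (P5). If $x$ and $y$ are even, then $\beta\Sq_2=\Sq_1$ on $\bar x$ and $\bar y$, so that $\partial$ takes the same value on the right-hand side of (P4). If they are odd, then $\beta\Sq_1\bar x=\bar x^2$ and $\beta\theta(x)=(\beta\bar x)^2$, and likewise for $y$. Hence $\partial$ takes the value \eqref{eq-theta} on the right-hand side of (P5). In both cases the two sides reduce to $\bar x^2\bar y^2$. \qed

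\section{A recognition criterion for Witt systems}\label{sec-recognition}

In a Witt system each $I_r$ is an ideal, by (M1). The quotients $Q_r\cA$ are strictly commutative for $2\le r\le\infty$, by (M2). In this section we bound these algebras from above using only the relations.

\subsection{Subsystems}

\begin{lemma}\label{lm-sub}
Let $\cA$ be a Witt system. Fix $p$ and $r<\infty$, and let $G\subset\cA_r$ be a graded subalgebra stable under $d$. If $r\ge2$, assume that $G$ contains $I_r$ and $\PP(\cA_{r-1}^\ev)$. If $r=1$, assume that $G$ is stable under $\Sq_1$ and $\Sq_2$. Put
\[
\cA'_\infty=\{u:\rho_ru\in G\},\qquad \cA'_s=\{x:F^{s-r}x\in G,\ F^{s-r}dx\in G\}\quad(r\le s<\infty),
\]
and let $\cA'$ agree with $\cA$ in the levels $s<r$ and at the other primes. Then $\cA'$ is a sub-Witt system of $\cA$, and $\cA'_r=G$.
\end{lemma}

\begin{proof}
In level $s\ge r$, write $\lambda=F^{s-r}$ and $\mu=F^{s-r}d$. The map $\lambda$ is multiplicative and $\mu$ is a derivation over $\lambda$. As long as all levels involved are at least $r$, we have
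\begin{gather*}
\lambda F=\lambda,\quad \mu F=p\mu,\quad \lambda V=p\lambda,\quad \mu V=\mu,\quad \lambda\rho_s=\rho_r,\quad \mu\rho_s=0,\quad \rho_r\delta_s=\mu,\\
\lambda\PP x=(\lambda x)^p,\qquad \mu\PP x=(\lambda x)^{p-1}\mu x+p^{s-r}V^{r-1}\Sq_1\partial x .
\end{gather*}
For $x\in\cA'_s$, the last term lies in $I_r$ if $r\ge2$, and in $\Sq_1G$ if $r=1$. It remains to consider the operations which start from a level $s<r$ or from another prime. The maps $V$ and $\PP$ send level $r-1$ into $G$ by hypothesis. For $s<r$, the map $\rho_r\delta_s=dV^{r-s}$ has its image in $I_r$. If $\delta$ belongs to another prime, then $\rho_r\delta=0$.
\end{proof}

\subsection{Cartan bases}
Let $\cG$ be a family of elements of a Witt system, of various levels. For a fixed $p$, we discard the members which belong to other primes, and we define a family $\cG_r$ in level $r$. A member $g$ of level $s$ contributes to $\cG_r$ the elements
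\[
\begin{array}{ll}
\rho_rg&\text{if }s=\infty,\\[2pt]
F^{s-r}g\ \text{ and }\ F^{s-r}dg&\text{if }r\le s<\infty,\\[2pt]
\PP^{r-s}g\ \text{ and }\ d\,\PP^{r-s}g&\text{if $s<r$ and $g$ is even.}
\end{array}
\]
An odd member of level $s<r$ contributes nothing. In particular $\cG_1$ consists of the elements $\bar g$ and $\partial g$.

\begin{definition}
A family $\cG$ in a Witt system $\cH$ is a \emph{Cartan basis} if its members have positive degrees, all but finitely many of them have level $1$, and for each $p$ there is a graded ideal $J\subset\cH_1$, stable under $\beta$ and acyclic, with the following properties.
\begin{enumerate}
\item[(C1)] $\cH_1/J$ is the free strictly commutative $\Fp$-algebra on $\cG_1$.
\item[(C2)] $\cH_1$ is generated as an algebra by $\cG_1$, odd elements and $\beta$-boundaries.
\item[(C3)] $\Sq_1\beta g\in J$ for every even member $g$ of level $1$.
\end{enumerate}
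\end{definition}

\begin{proposition}\label{prop-recognition}
Let $\phi:\cA\to\cH$ be a morphism of Witt systems, where $\cH$ is exact and of finite type. Let $\cG$ be a family in $\cA$. Assume that
\begin{enumerate}
\item[(a)] $\phi$ is bijective in level $1$, for every $p$;
\item[(b)] $\cA$ is generated as a Witt system by $\cG$ and by its elements of level $1$;
\item[(c)] $\phi(\cG)$ is a Cartan basis of $\cH$.
\end{enumerate}
Then $\phi$ is an isomorphism.
\end{proposition}

\begin{proof}
By lemma \ref{lm-compare} and (a), it suffices to show that $Q_r\phi$ is bijective for $2\le r\le\infty$. For $r$ finite we consider the morphisms of $\Fp$-algebras
\[\Sym(\cG_r)\longrightarrow Q_r\cA\longrightarrow Q_r\cH ,\]
and we show that the first is onto and that the composite is bijective.

\medskip\noindent{\bf Step 1: The first map is onto.}
We argue by induction on $r\ge2$. Let $G\subset\cA_r$ be the subalgebra generated by $I_r$ and $\cG_r$. It is stable under $d$.

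By (P2) and (P4), the map $\PP:\cA_{r-1}^\ev\to Q_r\cA$ is additive and multiplicative. By (P5) it kills the products of two odd elements. By (P1) it kills the image of $V$. It also kills the image of $d$, because
\[\PP\,dy=\rho_r(\delta_{r-1}y)^p=(dVy)^p .\]
In particular it kills the even part of $I_{r-1}$. Now $Q_{r-1}\cA$ is generated by $\cG_{r-1}$, odd elements and boundaries. This follows from (a) and (C2) if $r=2$, and from the inductive hypothesis otherwise. Hence the image of $\PP$ in $Q_r\cA$ is generated by the elements $\PP t$, where $t\in\cG_{r-1}$ is even and is not a boundary. Such an element $t$ is of one of two kinds. Either $t=\PP^{r-1-s}g$ with $s\le r-1$, and then $\PP t\in\cG_r$. Or $t=Ft'$ with $t'\in\cG_r$, and then $\PP t=t'^{\,p}$.

Thus $G$ contains $\PP(\cA_{r-1}^\ev)$, and lemma \ref{lm-sub} applies. The subsystem $\cA'$ contains $\cG$ and all the elements of level $1$. By (b) it is equal to $\cA$, so that $G=\cA_r$.

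\medskip\noindent{\bf Step 2: The composite is bijective.}
This is the classical computation of \cite{browder}. We omit $\phi$ from the notation. Put $B_1=\cH_1/J$, and $B_r=Q_r\cH$ for $r\ge2$. By \eqref{eq-pages} and the acyclicity of $J$, the map $F$ induces isomorphisms of algebras $B_{r+1}\simeq H(B_r,d)$ for all $r\ge1$. We have $B_1=\Sym(\cG_1)$ by (C1).

Assume that $B_r=\Sym(\cG_r)$. The generators coming from members of level greater than $r$ are cycles, and they are the images under $F$ of the corresponding elements of $\cG_{r+1}$. The other generators come in pairs $(t,dt)$. If $t$ is odd, the factor $\Lambda(t)\otimes\Fp[dt]$ has homology $\Fp$. If $t$ is even, the factor $\Fp[t]\otimes\Lambda(dt)$ has homology $\Fp[t^p]\otimes\Lambda(t^{p-1}dt)$. In $B_r$ we have
\[t^p=F\PP t,\qquad t^{p-1}dt=Fd\,\PP t .\]
Indeed the last term of (P3) lies in $I_r$ if $r\ge2$, and in $J$ if $r=1$, by (C3). The K\"unneth formula now gives $B_{r+1}=\Sym(\cG_{r+1})$.

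\medskip\noindent{\bf Step 3: The level $\infty$.}
Let $\cG_\infty$ consist of the members of level $\infty$. The only operations with values in $\cA_\infty$ are the algebra operations and the maps $\delta_r$. By (b), the map from the $\kk$-algebra $\Sym(\cG_\infty)$ to $Q_\infty\cA$ is therefore onto. Fix a degree and a prime. For $r$ large, the only elements of $\cG_r$ of at most this degree are the $\rho_rg$ with $g\in\cG_\infty$. By step 2, the composite $\Sym(\cG_\infty)\to Q_\infty\cH$ is thus bijective modulo every $p$. Its source and target are free of finite rank in each degree, so it is bijective. Hence $Q_\infty\phi$ is bijective.
\end{proof}

\section{The cohomology of products of Eilenberg--Mac Lane spaces}\label{sec-EM}

Let $K$ be as in theorem \ref{thm-main}. We fix $p$ and put $H=H^*(K;\Fp)$. Let $E\subset H$ be spanned by the classes $\bar x_i$ and $\partial x_i$, for the fundamental classes which are integral or belong to $p$. It is stable under $\beta$, which acts by \eqref{eq-bar}.

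\subsection{The theorem of Cartan and Serre}
We keep the convention $P^i=\Sq^{2i}$ for $p=2$. By a \emph{word} we mean a composite
\begin{equation}\label{eq-word}
w=P^{i_1}\beta^{\varepsilon_1}P^{i_2}\cdots\beta^{\varepsilon_{k-1}}P^{i_k},\qquad k\ge1,\quad i_k\ge1,\quad i_j\ge p\,i_{j+1}+\varepsilon_j,
\end{equation}
with $\varepsilon_j\in\{0,1\}$. Its excess is $e(w)=2i_1-\deg(\beta^{\varepsilon_1}P^{i_2}\cdots P^{i_k})$. We put
\[
U=\bigoplus_n\ \bigoplus_{e(w)<n}w\,E^n ,
\]
where $w\,E^n$ is a copy of $E^n$ placed in degree $n+\deg w$. For $p=2$ we write $U=U'\oplus U''$, where $U''$ collects the summands with $e(w)=n-1$. For $p$ odd we put $U'=U$. The classical computation may be stated as follows.

\begin{theorem}[\cite{serre,cartan}]\label{thm-CS}
\begin{enumerate}
\item[(i)] $H$ is the unstable algebra generated by $E$, subject only to the given action of $\beta$ on $E$.
\item[(ii)] If $p$ is odd, then $H=\Sym(E\oplus U\oplus\beta U)$.
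\item[(iii)] If $p=2$ and $K$ is simply connected, then $H$ is the polynomial algebra on $E\oplus U\oplus\beta U'$.
\end{enumerate}
\end{theorem}

In case (iii), $\Sq_1$ maps the odd part of $E\oplus U\oplus\beta U'$ isomorphically onto $U''$. To see this, let $y=\beta^{\varepsilon}P^{i_2}z$ have degree $2i_1+1$, so that $\Sq_1y=P^{i_1}y$. The condition $i_1\ge2i_2+\varepsilon$ in \eqref{eq-word} is equivalent to $|z|>2i_2+\varepsilon$, which says that $y$ is a polynomial generator. If $y\in E$, the condition $i_1\ge1$ holds because $K$ is simply connected. In particular $U''$ is odd.

\begin{proposition}\label{prop-J}
Assume that $p$ is odd or that $K$ is simply connected. Let $J\subset H$ be the ideal generated by $U^\odd$ and $\beta U^\odd$. Then $J$ is acyclic, and
\[H/J=\Sym(E\oplus U^\ev\oplus\beta U^\ev).\]
If $p=2$, then $\Sq_1a\in J$ for every odd element $a$.
\end{proposition}

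\begin{proof}
First let $p=2$. Let $B$ be the polynomial algebra on $E\oplus U'\oplus\beta U'$. It is stable under $\beta$. Let $y$ run through a basis of its odd generators, and put $y_j=\Sq_1^jy$. Then
\[H=B[y_j:j\ge1],\qquad \beta y_{j+1}=y_j^2\quad(j\ge0).\]
The square-free monomials in the $y_j$, $j\ge1$, form a basis of $H$ over the differential algebra $B[y_j^2:j\ge1]$. This exhibits $H$ as the Koszul complex, over that algebra, of the regular sequence of cycles $(y_j^2)_{j\ge0}$. The morphism of algebras
\[H\longrightarrow\Sym(E\oplus U'\oplus\beta U'),\]
which kills the $y_0^2$ and the $y_j$ for $j\ge1$, is therefore a quasi-isomorphism.

For $p$ odd, $H$ is equal to this target. For every $p$, the target is the tensor product of $\Sym(E\oplus U^\ev\oplus\beta U^\ev)$ with the Koszul algebra $\Lambda(U'^{\,\odd})\otimes S(\beta U'^{\,\odd})$, whose homology is $\Fp$. We obtain a surjective quasi-isomorphism from $H$ to the first factor, and its kernel is $J$.

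Finally let $p=2$. An odd monomial can be written $yb$ with $y$ an odd generator. Then $\Sq_1y\in U''$, and $\Sq_1(yb)=b^2\,\Sq_1y+\beta(\Sq_1y)\,\Sq_1b$ lies in $J$.
\end{proof}

\subsection{Proof of theorem \ref{thm-main}(ii)}
Let $\cA$ be the free integral unstable algebra on symbols $x_i$ of the given degrees and levels. By part (i) of the theorem there is a morphism $\phi:\cA\to\cH(K)$ sending them to the fundamental classes. Its target is exact and of finite type. We check the hypotheses of proposition \ref{prop-recognition}.

\medskip\noindent{\bf Step 1: The level $1$.}
Let $G\subset\cA_1$ be the unstable subalgebra generated by the $\bar x_i$ and $\partial x_i$. The subsystem $\cA'$ of lemma \ref{lm-sub} is stable under the Steenrod operations at all primes, and it contains the $x_i$. Hence $G=\cA_1$. By theorem \ref{thm-CS}(i) and \eqref{eq-bar}, there is a morphism of unstable algebras $H\to\cA_1$ which is a section of $\phi$. We have just shown that it is onto. This proves (a).

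\medskip\noindent{\bf Step 2: The Cartan basis.}
Let $\cG$ consist of the $x_i$, except those which correspond to factors $K(\Z/2,1)$, together with a basis of $U^\ev\subset H\simeq\cA_1$ for each prime. Condition (b) holds, since the omitted generators and the values of the Steenrod operations lie in level $1$.

For $p$ odd, theorem \ref{thm-CS} and proposition \ref{prop-J} give (C1)--(C3). For $p=2$ they do so for the product of the simply connected factors of $K$. The remaining factors contribute nothing to $U$, and we treat them directly. The mod $2$ cohomology of $K(\Z,1)$ is $\Lambda(\bar x)$, and that of $K(\Z/2^s,1)$ for $s\ge2$ is $\Lambda(\bar x)\otimes\mathbb{F}_2[\partial x]$. For these we take $J=0$. That of $K(\Z/2,1)$ is $\mathbb{F}_2[x]$ with $\beta x=x^2$, and we take for $J$ the acyclic ideal $(x)$. By the K\"unneth formula, the ideal of $H$ generated by the ideals of the factors is acyclic and satisfies (C1)--(C3). This proves (c), and $\phi$ is an isomorphism. \qed

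\section{The cohomology ring of $K(A,n)$}\label{sec-ring}

In this section $\kk=\Zp$, and $A$ is a finitely generated abelian group. We assume that $n\ge2$, or that $p$ is odd and $n\ge1$. We apply the notation of section \ref{sec-EM} to $K=K(A,n)$. Thus $E$ consists of $\Hom(A,\Fp)$ in degree $n$ and $\Ext(A,\Fp)$ in degree $n+1$. The spaces $U$, $U'$ and $U''$ are direct sums of shifted copies of these two functors, since words are additive operations. Theorem \ref{thm-CS} and proposition \ref{prop-J} therefore describe the differential algebras $H$ and $H/J$ functorially in $A$.

\subsection{The free strict Witt systems}

\begin{proposition}\label{prop-strict}
Let $N$ be a sum of elementary complexes in positive degrees, with finitely many summands in each degree and finitely many of level greater than $1$. Then $\cH(\Sym N)$ is the free strict Witt system on the Bockstein module $\cH(N)$.
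\end{proposition}

\begin{proof}
Let $\cA$ be the free strict Witt system on the family $\cG$ of tautological classes. By lemma \ref{lm-sub} and (M2), $\cA_1$ is strictly commutative and generated by $\cG_1$. The differential of $N$ is divisible by $p$, so that $\cH_1(\Sym N)=\Sym(\cG_1)$. Hence $\cA\to\cH(\Sym N)$ is bijective in level $1$. Proposition \ref{prop-recognition} applies, with $J=0$.
\end{proof}

The functor $\Sym$ does not preserve quasi-isomorphisms in general. The proposition shows that $\cH(\Sym N)$ nevertheless depends functorially on $\cH(N)$. The map induced by a morphism may be computed from any chain map which realizes it.

For a positively graded $\Fp$-vector space $T$ of finite type, let $M_T$ be the complex $\tilde T\xrightarrow{p}\tilde T$, where $\tilde T$ is a free $\kk$-module lifting $T$. Then $\cH(M_T)$ is the free Bockstein module on $T$ placed in level $1$. We obtain a functor of $A$:
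\[
\cS(A,n)=\cH\big(\Sym(M_A\oplus M_{U^\ev})\big),\qquad\text{with}\qquad \cS_1(A,n)=H/J .
\]

\subsection{The description of the ring}
In the following statement $\epsilon$ is a graded commutative variable of degree $-1$ and square zero, so that $x\mapsto\bar x+\epsilon\,\partial x$ is a morphism of rings.

\begin{theorem}\label{thm-ring}
\begin{enumerate}
\item[(i)] There are isomorphisms of graded rings, natural in $A$:
\begin{align*}
H^*(K(A,n);\Zp)&\simeq\cS_\infty(A,n)\times_{Z(H/J)}Z(H),\\
H^*(K(A,n);\Z/p^r)&\simeq\cS_r(A,n)\times_{Z(H/J)[\epsilon]}Z(H)[\epsilon]\qquad(r\ge2).
\end{align*}
The maps from $\cS(A,n)$ in these fibre products are $u\mapsto\bar u$ and $x\mapsto\bar x+\epsilon\,\partial x$.
\item[(ii)] If $p$ is odd, there is a natural isomorphism of Witt systems
\[\cH(K(A,n))\simeq\cH\big(\Sym(M_A\oplus M_U)\big).\]
\end{enumerate}
\end{theorem}

The ring $H^*(K(A,n);\Z)$ is recovered from (i). In each degree it consists of the families of $p$-local classes which have the same rational image.

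\begin{proof}
If $p$ is odd, $\cH(K)$ is a strict Witt system. The morphism \eqref{eq-fund} and the inclusion $U\subset H$ define, by proposition \ref{prop-strict}, a natural morphism $\cH(\Sym(M_A\oplus M_U))\to\cH(K)$. It is bijective in level $1$ by theorem \ref{thm-CS}(ii). Proposition \ref{prop-recognition} applies to the tautological classes, with the zero ideal, and gives (ii).

We now prove (i). Let $\cJ\subset\cH(K)$ be the Bockstein submodule generated by $J$.

\medskip\noindent{\bf Step 1: $\cH(K)/\cJ$ is a strict Witt system.}
By (M1) we have $V^{r-1}j\cdot x=V^{r-1}(j\bar x)$ and $\delta_1j\cdot u=\delta_1(j\bar u)$. Since $d$ is a derivation, it follows that $\cJ$ is an ideal in each level.

If $p=2$, then $J$ contains $\Sq_1a$ and $a^2=\beta\Sq_1a$ for every odd $a$. Hence all the terms of (M2), (P3), (P4) and (P5) which contain $\Sq_1$ or $\Sq_2$ lie in $\cJ$.

It remains to see that $\PP$ passes to the quotient. By (P2), it suffices to show that $\PP$ sends a spanning set of $\cJ_r^\ev$ into $\cJ_{r+1}$. For the elements $\rho_r\delta_1j$, and for the elements $V^{r-1}j$ with $r\ge2$, this follows from (P1). The space $J^\ev$ is spanned by products $y\cdot a$ and $\beta y\cdot b$, where $y\in U^\odd$, $a$ is odd and $b$ is even. The first kind is covered by (P5). The second is covered by (P4), since $\beta y=\rho_1\delta_1y$.

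\medskip\noindent{\bf Step 2: Conclusion.}
The morphism \eqref{eq-fund} and the inclusion $U^\ev\subset H$ now define a natural morphism $\cS(A,n)\to\cH(K)/\cJ$. It is bijective in level $1$ by proposition \ref{prop-J}, and its target is exact of finite type by lemma \ref{lm-acyclic}(a). By proposition \ref{prop-recognition}, it is an isomorphism. We have thus obtained natural surjections of rings $\cH_r(K)\to\cS_r(A,n)$, with kernels $\cJ_r$. By lemma \ref{lm-acyclic}(b), these kernels map isomorphically to the kernels of $Z(H)\to Z(H/J)$ and of $Z(H)[\epsilon]\to Z(H/J)[\epsilon]$ respectively. The squares in question are therefore cartesian.
\end{proof}

\subsection{The de Rham--Witt complex}
Let $T$ be concentrated in positive even degrees, and let $R=S(T)$. We denote by $W_r\Omega^*_R$ the de Rham--Witt complex of length $r$ of $R$ \cite{illusie}, and by $[a]$ the Teichm\"uller representative of $a\in R$. We grade $W_r\Omega^*_R$ by giving $V^j[a]$ the degree $p^{r-1-j}|a|$ and $d$ the degree $1$.

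\begin{proposition}\label{prop-dRW}
There are isomorphisms of graded rings $W_r\Omega^*_R\simeq\cH_r(\Sym M_T)$, natural in $T$ and compatible with $F$, $V$ and $d$, which send $V^j[a]$ to $V^j\PP^{r-1-j}a$.
\end{proposition}

\begin{proof}
Let $\tilde R=S(\tilde T)$. Then $\Sym M_T$ is the de Rham algebra $\Omega^*_{\tilde R}$, with its differential multiplied by $p$. Choose a basis $(t_i)$ of $\tilde T$. The rule $t_i\mapsto t_i^p$, $dt_i\mapsto t_i^{p-1}dt_i$ defines a morphism of differential algebras $\Phi:\Sym M_T\to\Omega^*_{\tilde R}$. Modulo $p$ it induces the inverse Cartier isomorphism, as in \cite{franjou}. Hence it induces isomorphisms modulo every $p^r$.

By a theorem of Illusie and Raynaud, following Katz \cite[III, 1.4 and 1.5]{IR}, there are ring isomorphisms $W_r\Omega^*_R\simeq H^*(\Omega^*_{\tilde R}/p^r)$. They send $V^j[a]$ to the class of $p^j\tilde a^{\,p^{r-j}}$, where $\tilde a$ lifts $a$, and they transform $F$, $V$ and $d$ into reduction, multiplication by $p$ and the Bockstein map. Since $\Phi\tilde a\equiv\tilde a^p$ modulo $p$, this class is the image under $\Phi$ of the class of $p^j\tilde a^{\,p^{r-1-j}}$, which is $V^j\PP^{r-1-j}a$. The resulting isomorphism is natural, because the elements $V^j[a]$ with $a$ homogeneous generate $W_r\Omega^*_R$ as a differential ring.
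\end{proof}

The ring $\cH_\infty(\Sym M_T)$ is torsion in positive degrees. The maps $\delta_r$ therefore identify its augmentation ideal with the colimit along $V$ of the positive degree parts of the $W_r\Omega^*_R$, shifted by one. By (M1), the product is given by $\delta_rx\cdot\delta_ry=\delta_r(x\,dy)$.

If $A$ is free, then $M_A$ is $A^\vee=\Hom(A,\kk)$ placed in degree $n$. If $pA=0$, then $M_A=M_T$ for $T=\Hom(A,\Fp)$ placed in degree $n$. We obtain the following.

\begin{corollary}
If $A$ is free, then $\cS_r(A,n)\simeq\Sym(A^\vee)\otimes W_r\Omega^*_R$ with $R=S(U^\ev)$. If $pA=0$ and $n$ is even, then $\cS_r(A,n)\simeq W_r\Omega^*_R$ with $R=S(\Hom(A,\Fp)\oplus U^\ev)$.
\end{corollary}

\begin{example}
Let $A$ be free and $n=3$. The only words which occur are $P^{p^{k-1}}\cdots P^pP^1$, so that $U$ is odd. Hence
\[H^*(K(A,3);\Zp)\simeq\Lambda(A^\vee)\times_{\Lambda(A^\vee/p)}Z(H).\]
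Up to a regrading, the differential algebra $H$ is dual to the Koszul algebra of \cite[\S6]{BMT} if $p$ is odd, and to the skew Koszul algebra introduced there if $p=2$.
\end{example}

\begin{example}
Let $A$ be free and $n=4$. Then $U^\ev$ has one copy of $A^\vee/p$ in each degree $2p^k+2$, for $k\ge1$. Let $p=2$. The degree $12$ part of $W_2(R)$ is spanned by the $[t]$ and the $V(tt')$, with $t,t'\in A^\vee/2$. Sending these to $t^2/4$ and $tt'/2$ identifies it with the group of quadratic forms $A/2\to\mathbb{Q}/\Z$, which is dual to $\Gamma^2_\Z(A/2)$. This accounts for the $4$-torsion summand of $H_{12}(K(A,4);\Z)$ found in \cite[appendix B]{BMT}.
\end{example}

\section{Cosimplicial rings and $E_\infty$-algebras}\label{sec-variants}

Let $M$ be a finite sum of elementary complexes. We consider two further universal examples.
\begin{enumerate}
\item[(a)] $C=\EE M$. Its cohomology classes are the operations on the cohomology of $E_\infty$-algebras.
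\item[(b)] $M$ lies in positive degrees, and $C$ is the normalized complex of the symmetric algebra on the cosimplicial module associated to $M$. It is an $E_\infty$-algebra, and its cohomology classes are the operations on the cohomology of torsion-free cosimplicial commutative rings. For $M=M_A$, its weight $d$ component is the linear dual of a complex computing the derived functors $L_*\Gamma^d(A,n)$.
\end{enumerate}
The algebra $\cH_1(C)$ carries operations $P^i$, with $i\in\Z$ in case (a) and $i\ge0$ in case (b). They satisfy the Cartan, Adem and instability relations in the form given in \cite{may}, where $P^0$ is not the identity. The analogue of theorem \ref{thm-CS} is known, see \cite[IX.2.1]{BMMS} for (a) and \cite{priddy} for (b). It states that $\cH_1(C)$ is free for these operations on $E=\cH_1(M)$, and that it has the algebra generators listed in theorem \ref{thm-CS}(ii),(iii). The condition $i_k\ge1$ in \eqref{eq-word} is dropped in case (a) and is replaced by $i_k\ge0$ in case (b). No connectivity hypothesis is needed. We define $U$ and $J$ with these words.

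\begin{theorem}\label{thm-variants}
In both cases $\cH(C)$ is free on the tautological classes of $M$, among the Witt systems whose algebras of level $1$ are equipped with such operations $P^i$. For $\kk=\Zp$, theorem \ref{thm-ring} holds with $\cH(C)$ and $M$ in place of $\cH(K(A,n))$ and $M_A$, naturally in $M$.
\end{theorem}

\begin{proof}
By theorem \ref{thm-relations}, $\cH(C)$ is a Witt system. It is graded by the weight, which is multiplied by $p$ under $\PP$ and $P^i$, and each weight component of $C$ is of finite type. We grade $M_U$ and $\Sym(M\oplus M_U)$ by the weight too, with the same finiteness property.

Lemma \ref{lm-acyclic} applies in each weight. In proposition \ref{prop-recognition}, finiteness and the positivity of the degrees were used only in step 3, to ensure that the members of finite level contribute nothing to a given degree of $Q_r\cH$ for $r$ large. Here they contribute nothing to a given weight for $r$ large, since they have positive weights. Hence propositions \ref{prop-recognition} and \ref{prop-strict} hold in the weighted setting.

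The proof of proposition \ref{prop-J} used simple connectivity only to ensure that $\Sq_1y\in U$ for $y\in E$ odd. With the present words this is always true, so that there are no exceptional factors. The remaining arguments of sections \ref{sec-EM} and \ref{sec-ring} depend on $K$ only through theorem \ref{thm-CS}, and they apply with the analogue just quoted.
\end{proof}

\end{document}
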